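\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator*{\Res}{Res}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\bp}{\mathbb{P}}
\newcommand{\bc}{\mathbb{C}}
\newcommand{\bz}{\mathbb{Z}}
\newcommand{\ca}{\mathcal{A}}
\newcommand{\cc}{\mathcal{C}}
\newcommand{\cd}{\mathcal{D}}
\newcommand{\ci}{\mathcal{I}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\cs}{\mathcal{S}}
\newcommand{\pp}{\mathbf{p}}
\newcommand{\WW}{\mathbf{W}}

\title{Topological Recursion for Gromov--Witten Invariants\\ of Curves of Every Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

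\begin{abstract}
We prove that the Eynard--Orantin topological recursion computes the stationary Gromov--Witten invariants of a smooth projective curve of any genus $h$, although the quantum cohomology is not semisimple for $h\geq1$. The spectral curve has two ramification points and carries an auxiliary parameter $m$. The invariants are the limits at $m=0$ of the Laurent coefficients of its correlators. For $h=0$ we recover the Norbury--Scott curve, and for $h=1$ we obtain an explicit elliptic spectral curve. The method also gives the descendants of the unit class, and a remodelling theorem for local Calabi--Yau curves of every genus. The proof transports the local loop equations of $\bp^1$ along a deformation of the Plancherel measure.
\end{abstract}

\section{Introduction}

The stationary Gromov--Witten invariants of $\bp^1$ are the Laurent coefficients of the topological recursion correlators of the curve $x=z+1/z$, $y=\ln z$. This was conjectured by Norbury and Scott \cite{NS} and proven in \cite{DOSS}. Borot and Norbury \cite{BN} showed that the same correlators store the non-stationary invariants, and that their local loop equations imply the Virasoro constraints of $\bp^1$. Virasoro constraints hold much more widely. Okounkov and Pandharipande proved them for all target curves \cite{OPVir}, and a proof for all smooth projective varieties has recently been announced \cite{Vir}. The known link with topological recursion, on the other hand, goes through the Givental--Teleman reconstruction \cite{DOSS,Tel}, which requires semisimple quantum cohomology. This excludes every curve except $\bp^1$. In this paper we find a topological recursion for all of them.

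Let $X$ be a smooth projective curve of genus $h$, and let $\omega\in H^2(X)$ be the class of a point. The connected stationary invariants of genus $g$ and degree $d$ are
\[
\Big\langle\prod_{i=1}^n\tau_{b_i}(\omega)\Big\rangle_g^d=\int_{[\overline{\mathcal M}_{g,n}(X,d)]^{\rm vir}}\prod_{i=1}^n\psi_i^{b_i}\,{\rm ev}_i^*\omega .
\]
They vanish unless the integer
\begin{equation}\label{excess}
e(d)=\sum_{i=1}^n b_i+d(2h-2)-(2g-2)
\end{equation}
is zero. When all $b_i=1$ they are the simple Hurwitz numbers of $X$.

The spectral curve $\cc_h(q,m)$ depends on the degree variable $q$ and on a parameter $m\neq0$. It is defined when $qm^{2h-2}$ is small and non-zero. The underlying Riemann surface is a neighbourhood $\cs$ of the closed disc $\{|z|\geq1\}\subset\bp^1$, and
\[
x=\gamma\Big(z+\frac1z\Big),\qquad y=\ln(\gamma z)+\text{holomorphic},\qquad \omega_{0,2}=\frac{\dd z_1\dd z_2}{(z_1-z_2)^2}+\text{holomorphic},
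\]
with $y=\ln x+O(x^{-2})$ at $z=\infty$. Put
\[
C(x_1,x_2)=\frac{\dd x_1\dd x_2}{(x_1-x_2)^2},\qquad W_{0,2}=\omega_{0,2}-C .
\]
The constant $\gamma$ and the holomorphic parts solve the equations
\begin{align}
y(z)+y(1/z)-\ln q&=h\,\big[y(x+\ii m)+y(x-\ii m)\big] \pmod{2\pi\ii},\label{RH1}\\
W_{0,2}(z,z_2)+W_{0,2}(1/z,z_2)+C(x,x_2)&=h\,\big[W_{0,2}(x+\ii m,z_2)+W_{0,2}(x-\ii m,z_2)\big]\label{RH2}
\end{align}
for $z$ near the unit circle, where the points $x\pm\ii m$ are taken in the sheet $|z|>1$. The solution we use is constructed in Sections~\ref{sec:curve} and~\ref{sec:proof1}. For $h=0$ the right-hand sides vanish, $\gamma=\sqrt q$, and we have the Norbury--Scott curve. As in \cite{BN}, we extract Laurent coefficients with the functionals
\[
\ci_b[f]=-\Res_{z=\infty}\frac{x^{b+1}}{(b+1)!}\,f .
\]

\begin{theorem}\label{main}
Let $\omega_{g,n}$ be the correlators of $\cc_h(q,m)$. For $n\geq1$, $2g-2+n>0$ and $b_1,\dots,b_n\geq0$ there is a convergent expansion
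\[
\ci_{b_1}\otimes\cdots\otimes\ci_{b_n}[\omega_{g,n}]=\sum_{d\geq0,\ e(d)\geq0}c_d\,q^d\,m^{e(d)},
\]
and $c_d$ is the Gromov--Witten invariant of $X$ whenever $e(d)=0$. In particular
\[
\sum_{d\geq0}q^d\Big\langle\prod_{i=1}^n\tau_{b_i}(\omega)\Big\rangle_g^d=\lim_{m\to0}\ \ci_{b_1}\otimes\cdots\otimes\ci_{b_n}[\omega_{g,n}].
\]
\end{theorem}

The limit makes sense for every $q\neq0$ if $h\neq1$, and for small $q\neq 0$ if $h=1$.

\begin{remark}
The terms with $e(d)>0$ cannot be avoided. For $h\geq1$ all stationary invariants with $(g,n)=(0,3)$ vanish. But $\omega_{0,3}$ has a pole at each ramification point of a spectral curve in the sense of Section~\ref{sec:TR}, so on a connected curve its expansion is never zero. The parameter $m$ plays a role similar to that of the equivariant parameter in \cite{FLZ1}.
\end{remark}

For an elliptic target, \eqref{RH1} and \eqref{RH2} can be solved in closed form, and the spectral curve becomes compact.

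\begin{theorem}\label{elliptic}
Let $X$ be an elliptic curve and let $q\neq0$ be small. Let $\omega_{g,n}$ be the correlators of the spectral curve $\bc^*/q^{\bz}$, with coordinate $v$ and
\[
x=\sum_{k\neq0}\frac{v^k}{1-q^k}\quad(|q|<|v|<1),\qquad y=\ln v,\qquad\omega_{0,2}=\sum_{k\in\bz}\frac{q^k\,\dd v_1\dd v_2}{(v_1-q^kv_2)^2}.
\]
If $n\geq1$ and $b_1+\dots+b_n=2g-2$, then
\[
\sum_{d\geq0}q^d\Big\langle\prod_{i=1}^n\tau_{b_i}(\omega)\Big\rangle_g^d=\frac1{(2\pi\ii)^n}\int_{|v_1|=\dots=|v_n|=1/2}\ \prod_{i=1}^n\frac{x(v_i)^{b_i+1}}{(b_i+1)!}\ \omega_{g,n}.
\]
\end{theorem}

Two further results are proven in Section~\ref{sec:more}. Theorem~\ref{nonstat} obtains the descendants of the unit class from an explicit deformation of $\cc_h(q,m)$. Theorem~\ref{local} gives a topological recursion for the local Calabi--Yau threefolds $L_1\oplus L_2\to X$. These are not toric when $h\geq1$, so they are not covered by the remodelling theorem \cite{BKMP,FLZ2}.

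The starting point is the formula of \cite{OPGro}, in which each handle of $X$ weights a partition by the product of its squared hook lengths $\ell_\square^2$. We replace $\hbar^2\ell_\square^2$ by $m^2+\hbar^2\ell_\square^2$, as one replaces an Euler class by a total Chern class. For $m\neq0$ the new factor has a logarithm, which is quadratic in the stationary insertions of $\bp^1$. We then show that a quadratic perturbation preserves the local loop equations, and changes only the global linear equation that singles out their solution. This gives topological recursion for the Plancherel measure with an arbitrary analytic two-body interaction (Theorem~\ref{general}). In each degree the answer is polynomial in $m$, so we may return to $m=0$.

Several ingredients come from earlier work. The deformed weight is that of the $U(1)$ gauge theory with $h$ adjoint fields of mass $m$, and related hook products appear in \cite{HRV}. For $h=1$ its limit shape was found by Nekrasov and Okounkov \cite{NO}, by a gluing of slits which also appears in \cite{KKN} and which we use in Section~\ref{sec:proof2}; a matrix model was proposed in \cite{Sul}. Perturbations of the Plancherel measure by a one-body potential were studied in \cite{Eyn,MN}. The principle that a two-body interaction modifies only $\omega_{0,1}$ and $\omega_{0,2}$ was established for continuous particle systems by Borot, Eynard and Orantin \cite{BEO}. Quantum curves for Hurwitz numbers of an arbitrary base curve were found in \cite{HIL,LMS}. We know of no earlier spectral curve for the Gromov--Witten invariants of a curve of genus $h\geq2$.

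For $h\geq2$ our spectral curve is given by convergent series, and we do not claim that it can be compactified. Unlike \cite{BN}, we use the Virasoro constraints to treat the unit class and do not reprove them.

Section~\ref{sec:GW} expresses the invariants and their deformation as sums over partitions. Section~\ref{sec:TR} recalls topological recursion and the theorem for $\bp^1$. Section~\ref{sec:curve} constructs the spectral curves, and Section~\ref{sec:deform} deforms the loop equations. Theorems~\ref{main} and~\ref{elliptic} are proven in Section~\ref{sec:proofs}, and the two further results in Section~\ref{sec:more}. The appendix checks the first terms by hand.

\section{Gromov--Witten invariants}\label{sec:GW}

\subsection{Sums over partitions}

For a partition $\lambda$, define the shifted power sums $p_k(\lambda)$ by
\[
e_\lambda(t)=\sum_{i\geq1}e^{t(\lambda_i-i+1/2)}=\frac1t+\sum_{k\geq1}p_k(\lambda)\frac{t^k}{k!}.
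\]
The first sum converges for $\operatorname{Re}t>0$ and is continued meromorphically. Thus $p_1=|\lambda|-\frac1{24}$, and $p_2/2$ is the sum of the contents of $\lambda$. Let $\pp_\lambda$ be the linear functional on power series in $x$ with $\pp_\lambda[1]=0$ and $\pp_\lambda[x^k]=\hbar^kp_k(\lambda)$ for $k\geq1$. Its generating series is
\[
\WW_\lambda(x)=\sum_{k\geq1}\hbar^kp_k(\lambda)\frac{\dd x}{x^{k+1}}.
\]
Put $T(x)=\sum_{b\geq0}t^1_b\,x^{b+1}/(b+1)!$, and write $\ell_\square$ for the hook length of a box. The Gromov--Witten/Hurwitz correspondence \cite{OPGro} states that
\begin{equation}\label{GWH}
\exp\sum_{g,d}\hbar^{2g-2}q^d\Big\langle e^{\sum_bt^1_b\tau_b(\omega)}\Big\rangle_g^d=\sum_\lambda q^{|\lambda|}\prod_{\square\in\lambda}(\hbar\ell_\square)^{2h-2}\ e^{\pp_\lambda[T]/\hbar}.
\end{equation}

A weight $w(\lambda)\in q^{|\lambda|}\bc((\hbar))$ with $w(\varnothing)\neq0$ defines expectations $\sum_\lambda w(\lambda)A(\lambda)/\sum_\lambda w(\lambda)$ in $\bc((\hbar))[[q]]$, and hence cumulants $\kappa(A_1,\dots,A_n)$. We consider
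\begin{equation}\label{massive}
w(\lambda)=q^{|\lambda|}\prod_{\square\in\lambda}\frac{(m^2+\hbar^2\ell_\square^2)^h}{\hbar^2\ell_\square^2}.
\end{equation}
At $m=0$, formula \eqref{GWH} says that
\begin{equation}\label{cumGW}
\kappa\big(\WW(x_1),\dots,\WW(x_n)\big)=\sum_{g,d,b_i\geq0}\hbar^{2g-2+n}q^d\Big\langle\prod_{i=1}^n\tau_{b_i}(\omega)\Big\rangle_g^d\ \prod_{i=1}^n\frac{(b_i+1)!\,\dd x_i}{x_i^{b_i+2}}.
\end{equation}

\subsection{Hook lengths as a two-body interaction}

For a power series $V(x)$ and a symmetric power series $r(x,x')$, put
\begin{equation}\label{action}
S_{V,r}(\lambda)=\frac1\hbar\,\pp_\lambda[V]-\frac12\,\pp_\lambda^{\otimes2}[r]\ \in\bc[[\hbar]].
\end{equation}
We abbreviate $V_r(x)=\int_0^xr(x,x')\,\dd x'$ and $S_r=S_{V_r,r}$. The next lemma is a form of a standard identity for hook lengths.

\begin{lemma}\label{hooks}
If $r(x,x')=\varrho(x-x')$ with $\varrho$ even, then $\sum_{\square\in\lambda}\varrho(\hbar\ell_\square)=S_r(\lambda)-S_r(\varnothing)$.
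\end{lemma}

\begin{proof}
Let $N$ be at least the length of $\lambda$, and put $l_i=\lambda_i+N-i$ for $i\leq N$. By \cite[I.1, Example~1]{Mac},
\[
\sum_\square e^{t\ell_\square}+\sum_{i<j}e^{t(l_i-l_j)}=\sum_i\sum_{k=1}^{l_i}e^{tk}.
\]
Put $\varsigma=2\sinh(t/2)$ and $M(t)=\sum_ie^{t(l_i+1/2)}$. Adding the identities for $t$ and $-t$ gives
\[
2\sum_\square\cosh(t\ell_\square)=\frac{M(t)-M(-t)}{\varsigma}-M(t)M(-t)=-e_\lambda(t)e_\lambda(-t)-\frac1{\varsigma^2},
\]
where we used $e_\lambda(t)=e^{-Nt}(M(t)+1/\varsigma)$. By linearity it suffices to treat $\varrho(x)=\cosh(tx/\hbar)$, as a series in $t$. Since $\pp_\lambda[e^{tx/\hbar}]=e_\lambda(t)-1/t$, formula \eqref{action} gives $S_r(\lambda)=-\frac12e_\lambda(t)e_\lambda(-t)-\frac1{2t^2}$. The lemma follows, because $e_\varnothing=1/\varsigma$.
\end{proof}

Up to a factor independent of $\lambda$, the weight \eqref{massive} is therefore
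\begin{equation}\label{massive2}
(m^{2h}q)^{|\lambda|}\prod_\square(\hbar\ell_\square)^{-2}\ e^{S_{r_m}(\lambda)},\qquad r_m(x,x')=h\ln\Big(1+\frac{(x-x')^2}{m^2}\Big).
\end{equation}

\section{Topological recursion}\label{sec:TR}

\subsection{Definition}

A spectral curve consists of a Riemann surface, two functions $x$ and $y$ with meromorphic differentials, and a symmetric bidifferential $\omega_{0,2}$ whose only singularity is a double pole on the diagonal with biresidue $1$. We require that $\dd x$ has finitely many zeros, all simple, and that $\dd y$ is holomorphic and non-zero there. Let $\sigma$ be the local involution which preserves $x$ near such a zero. We put $\omega_{0,1}=-y\,\dd x$, using any local determination of $y$. For $2g-2+n>0$ and $I=\{2,\dots,n\}$, the correlators are \cite{EO}
\begin{align}
\omega_{g,n}(z_1,z_I)&=\sum_{\dd x(a)=0}\Res_{z=a}K(z_1,z)\Big[\omega_{g-1,n+1}(z,\sigma z,z_I)+\sum^{\circ}\omega_{g_1,1+|J|}(z,z_J)\,\omega_{g_2,1+|J'|}(\sigma z,z_{J'})\Big],\label{TR}\\
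K(z_1,z)&=\frac12\,\frac{\int_{\sigma z}^z\omega_{0,2}(z_1,\cdot)}{\omega_{0,1}(z)-\omega_{0,1}(\sigma z)}.\nonumber
\end{align}
The inner sum runs over $g_1+g_2=g$ and $J\sqcup J'=I$, omitting the terms which contain $\omega_{0,1}$. The correlators are symmetric and have poles only at the zeros of $\dd x$. Multiplying $x$ by a constant $c$ multiplies $\omega_{g,n}$ by $c^{2-2g-n}$.

\subsection{Local loop equations}

We say that a form is $O(\dd x^k)$ if its quotient by $\dd x^k$ is holomorphic at the zeros of $\dd x$. For all $g\geq0$ and $n\geq1$ the correlators satisfy the linear and quadratic loop equations \cite{BEO,BS}
\begin{gather}
\omega_{g,n}(z,z_I)+\omega_{g,n}(\sigma z,z_I)=O(\dd x),\label{LLE}\\
\omega_{g-1,n+1}(z,\sigma z,z_I)+\sum_{\substack{g_1+g_2=g\\ J\sqcup J'=I}}\omega_{g_1,1+|J|}(z,z_J)\,\omega_{g_2,1+|J'|}(\sigma z,z_{J'})=O(\dd x^2).\label{QLE}
\end{gather}
The following well-known fact is needed only for Theorem~\ref{elliptic}.

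\begin{lemma}\label{odd}
Near the zeros of $\dd x$, the part of $\omega_{g,n}$ which is odd under $\sigma$ in every variable depends only on $\sigma$, the odd part of $\omega_{0,1}$, and the part of $\omega_{0,2}$ which is odd in both variables.
\end{lemma}

\begin{proof}
Take the odd part of \eqref{TR} in $z_1,\dots,z_n$. The kernel then depends only on the stated data. The bracket is $P(z,\sigma z)$ for a symmetric bidifferential $P$. By symmetry it equals $P^{++}(z,z)-P^{--}(z,z)$, where the signs denote even and odd parts. The first term is $O(\dd x^2)$ by \eqref{LLE}, and gives no residue since $K\,\dd x^2$ is holomorphic in $z$. The second term is known by induction. For $(g,n)=(1,1)$, apply this argument to the difference of two choices of $\omega_{0,2}$, which is holomorphic.
\end{proof}

\subsection{The projective line}

We modify the unstable correlators by setting
\begin{equation}\label{Wdef}
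W_{0,1}=(\ln x-y)\,\dd x,\qquad W_{0,2}=\omega_{0,2}-C,\qquad W_{g,n}=\omega_{g,n}\ \text{ if }2g-2+n>0.
\end{equation}

\begin{proposition}[\cite{DOSS,NS}]\label{P1}
For the curve $x=\sqrt q\,(z+1/z)$, $y=\ln(\sqrt q\,z)$, $\omega_{0,2}=\dd z_1\dd z_2/(z_1-z_2)^2$, the expansion of $\sum_g\hbar^{2g-2+n}W_{g,n}$ at $z_i=\infty$ is the series \eqref{cumGW} for $X=\bp^1$.
\end{proposition}

The references take $q=1$, and $q$ is restored by \eqref{excess}. Sign conventions vary. Ours give $\ci_0^{\otimes3}[\omega_{0,3}]=q$ and $\ci_0[\omega_{1,1}]=-\frac1{24}$.

\section{Construction of the spectral curve}\label{sec:curve}

Fix $R>0$ and let $D=\{|x|<R\}$. Let $V$ be holomorphic near $\overline D$, and let $r$ be symmetric and holomorphic near $\overline D\times\overline D$. We construct a spectral curve $\cc(q,sV,sr)$ for small $q\neq0$ and $|s|\leq2$.

For small $u$ and $\gamma\neq0$ put $x=u+\gamma(z+1/z)$. The annulus $\ca=\{z:|x(z)|<R\}$ is a double cover of $D$ with involution $\sigma z=1/z$. We call $\{|z|>1\}\cup\{\infty\}$ the first sheet, and let $\cs$ be its union with $\ca$. The symbol $\oint$ denotes $\frac1{2\pi\ii}$ times the integral over the positively oriented circle $\Gamma=\{|x|=R\}$ in the first sheet. For a $1$-form $\varphi$ on $\Gamma$ we put
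\[
\co[\varphi](x)=\oint r(x,\xi)\,\varphi(\xi),\qquad x\in\overline D .
\]

\subsection{The function $y$}

\begin{proposition}\label{yprop}
There is $\varepsilon>0$ with the following property. For $0<|q|<\varepsilon$ and $|s|\leq2$ there are constants $u$, $\gamma^2$ and a function $y$, depending holomorphically on $(q,s)$, such that $y-\ln(\gamma z)$ is holomorphic on $\cs$, $y=\ln x+O(x^{-2})$ at $\infty$, $\dd y\neq0$ at $z=\pm1$, and
\begin{equation}\label{lin01}
y(z)+y(1/z)=\ln q+s\,\partial_x\big(V-\co[W_{0,1}]\big)\pmod{2\pi\ii},\qquad z\in\ca .
\end{equation}
At $s=0$ we have $u=0$, $\gamma^2=q$ and $y=\ln(\gamma z)$.
\end{proposition}

\begin{proof}
Put $w=\gamma z$ and $\Lambda=\gamma^2$, so that $x=u+w+\Lambda/w$. This makes sense also for $\Lambda=0$. Let $\mathcal H$ be the Banach space of continuous functions on $\overline D$ which are holomorphic in $D$. For $f\in\mathcal H$, expand $f(x)=\sum_{k\in\bz}f_kw^k$ on the circle $|w|=R/2$, and put $f_-=\sum_{k<0}f_kw^k$. The coefficients $f_k$ and the restriction of $f_-$ to $\Gamma$ are holomorphic in $(\Lambda,u,f)$, and $f_-=0$ when $\Lambda=0$. For $\Lambda\neq0$ the function $f_-$ extends holomorphically to $\cs$. Invariance of $f(x)$ under $\sigma$ gives $f_{-k}=\Lambda^kf_k$, that is,
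\begin{equation}\label{split}
f_-(z)+f_-(1/z)=f(x)-f_0 .
\end{equation}

Consider the following system for $(\Lambda,u,f)\in\bc^2\times\mathcal H$:
\begin{equation}\label{system}
\Lambda=q\,e^{f_0},\qquad u=f_{-1},\qquad f=s\,\partial_x\Big(V-\co\big[(\ln(x/w)-f_-)\,\dd x\big]\Big).
\end{equation}
At $q=0$ it has the solution $(0,0,sV')$. Since $f_-=0$ when $\Lambda=0$, the linearisation there is triangular in the order $\Lambda,u,f$, with identities on the diagonal. The implicit function theorem, together with compactness of the disc $|s|\leq2$, gives a unique nearby solution for $|q|<\varepsilon$, holomorphic in $(q,s)$.

Put $y=\ln w+f_-$. The second equation says that $y=\ln x+O(x^{-2})$. The other two, with \eqref{split}, give \eqref{lin01}. Finally $f_-=\sum_{k\geq1}\gamma^kf_kz^{-k}=O(\gamma)$ near the unit circle, so $\dd y\neq0$ at $z=\pm1$ if $\varepsilon$ is small enough.
\end{proof}

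\subsection{The bidifferential $\omega_{0,2}$}

The bidifferential
\[
W^\circ(z_1,z_2)=\frac{\dd z_1\dd z_2}{(z_1z_2-1)^2}=\frac{\dd z_1\dd z_2}{(z_1-z_2)^2}-C(x_1,x_2)
\]
satisfies $W^\circ(z,z_2)+W^\circ(1/z,z_2)=-C(x,x_2)$. It is holomorphic on $\cs\times\Gamma$, and it is $O(\gamma^2)$ on $\Gamma\times\Gamma$. After decreasing $\varepsilon$, the equation
\begin{equation}\label{dyson}
W_{0,2}(z_1,z_2)=W^\circ(z_1,z_2)-s\oint\!\!\oint W^\circ(z_1,\xi)\,r(\xi,\xi')\,W_{0,2}(\xi',z_2)
\end{equation}
is therefore solved by a convergent Neumann series. Every term of this series after the first is symmetric and holomorphic on $\cs\times\cs$. We put $\omega_{0,2}=W_{0,2}+C$, which completes the definition of $\cc(q,sV,sr)$. Changing the sign of $\gamma$ only changes the coordinate $z$ to $-z$, so the curve depends on $\gamma^2$ alone.

\begin{lemma}\label{linear}
For $(g,n)\neq(0,1)$ and $z\in\ca$, the correlators of $\cc(q,sV,sr)$ satisfy
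\begin{equation}\label{lingn}
W_{g,n}(z,z_I)+W_{g,n}(1/z,z_I)+\delta_{g,0}\delta_{n,2}\,C(x,x_2)=s\,\dd\co\big[W_{g,n}(\cdot,z_I)\big](x).
\end{equation}
\end{lemma}

\begin{proof}
For $(g,n)=(0,2)$, add \eqref{dyson} at $z$ and at $1/z$, and use $\oint C(x,\xi)f(\xi)=\dd f(x)$ for $x\in D$. Now let $\zeta$ be near $\pm1$. The integral of $C(x,\cdot)$ from $1/\zeta$ to $\zeta$ vanishes. Hence the form $\int_{1/\zeta}^\zeta\omega_{0,2}(z,\cdot)=\int_{1/\zeta}^\zeta W_{0,2}(z,\cdot)$ satisfies \eqref{lingn} without the term $C$. The right-hand side of \eqref{TR} depends on its first variable only through this form.
\end{proof}

\section{Deformation of the loop equations}\label{sec:deform}

\begin{theorem}\label{general}
Let $V$ and $r$ be as in Section~\ref{sec:curve}, and let $W_{g,n}$ be the differentials \eqref{Wdef} of $\cc(q,V,r)$. At fixed $x_i$ in the first sheet with $|x_i|\geq R$, they are holomorphic in $q$ for $|q|<\varepsilon$. The cumulants of the weight
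\[
q^{|\lambda|}\prod_{\square\in\lambda}(\hbar\ell_\square)^{-2}\ e^{S_{V,r}(\lambda)}
\]
are given by their expansions in $q$ and $1/x_i$:
\[
\kappa\big(\WW(x_1),\dots,\WW(x_n)\big)=\sum_{g\geq0}\hbar^{2g-2+n}\,W_{g,n}(x_1,\dots,x_n).
\]
\end{theorem}

We replace $(V,r)$ by $(sV,sr)$ and compare the Taylor series in $s$ of the two sides, at fixed $x_i$. Both will satisfy a system of loop equations which has only one solution.

\subsection{Formal loop equations}

Fix $q$ with $0<|q|<\varepsilon$, and let $\cs_0$ and $\ca_0$ be the surfaces at $s=0$. Consider a family $\Omega_{g,n}$, for integers $g\geq0$ and $n\geq1$, of symmetric multidifferentials which are formal power series in $s$. We call it \emph{admissible} if
\begin{itemize}\itemsep=0pt
\item[(i)] at $s=0$ it is the family $W_{g,n}$ of Proposition~\ref{P1};
\item[(ii)] the coefficients of positive powers of $s$ are meromorphic on $\cs_0^n$, with poles only along $z_i=\pm1$.
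\end{itemize}
Write $\Omega(z_1,\dots,z_n)=\sum_g\hbar^{2g-2+n}\Omega_{g,n}$. Let $\widehat\Omega$ be the same series with $\Omega_{0,1}$ replaced by $\Omega_{0,1}-\ln x\,\dd x$, which equals $-\ln(\sqrt q\,z)\,\dd x$ at $s=0$. Let $z$ be near $\pm1$, and let $x_I$ be a tuple of points of the first sheet with $|x_i|\geq R$. We put
\begin{align*}
L_I&=\widehat\Omega(z,x_I)+\widehat\Omega(1/z,x_I)+\frac{\delta_{|I|,0}}{\hbar}\big(\ln q\,\dd x+s\,\dd V\big)-s\,\dd\co\big[\Omega(\cdot,x_I)\big]+\delta_{|I|,1}\,C(x,x_I),\\
Q_I&=\Big[\widehat\Omega(z,z',x_I)+\sum_{J\sqcup J'=I}\widehat\Omega(z,x_J)\,\widehat\Omega(z',x_{J'})+\delta_{|I|,0}\,C(x,x')\Big]_{z'=1/z}.
\end{align*}
Here $\ln q$ is the determination $\ln(\sqrt q\,z)+\ln(\sqrt q/z)$. In $Q_\varnothing$ the term $C$ cancels the pole of $\Omega_{0,2}$ at $z'=1/z$. The \emph{formal loop equations} are
\begin{equation}\label{FLE}
L_I=0,\qquad Q_I=O(\dd x^2),
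\end{equation}
for all $I$ and at each order in $s$ and $\hbar$.

\begin{lemma}\label{unique}
At most one admissible family satisfies \eqref{FLE}.
\end{lemma}

\begin{proof}
Suppose that two solutions agree modulo $s^j$, where $j\geq1$, and let $\Delta_{g,n}$ be the difference of their coefficients of $s^j$. The linear equation gives $\Delta_{g,n}(1/z,x_I)=-\Delta_{g,n}(z,x_I)$. Hence $\Delta_{g,n}$ extends to a rational $1$-form in $z\in\bp^1$, with poles only at $\pm1$.

We show that $\Delta_{g,n}=0$ by induction on $2g-2+n$, starting from $(0,1)$. Consider the coefficient of $s^j\hbar^{2g-3+n}$ in $Q_I$, with $|I|=n-1$. By the inductive hypothesis, the two solutions give the same contribution except in the terms which pair $(g,n)$ with $(0,1)$. Their difference is
\[
2\ln(\pm z)\,\dd x\cdot\Delta_{g,n}(z,x_I)\qquad\text{near }z=\pm1 .
\]
This is $O(\dd x^2)$, and $\ln(\pm z)$ and $\dd x$ both have simple zeros. So $\Delta_{g,n}$ has no pole in $z$, and it vanishes. By analytic continuation in $x_I$ it vanishes on all of $\cs_0^n$.
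\end{proof}

\subsection{The correlators}

\begin{lemma}\label{TRside}
The Taylor series in $s$, at fixed $x_i$, of the differentials $W_{g,n}$ of $\cc(q,sV,sr)$ form an admissible family which satisfies \eqref{FLE}.
\end{lemma}

\begin{proof}
Condition (i) holds by construction. Differentiation at fixed $x_i$ is the Lie derivative along $\partial_s-\sum_i(\partial_sx_i/\partial_{z_i}x_i)\,\partial_{z_i}$. This vector field has poles only at $z_i=\pm1$, and it commutes with each involution $z_i\mapsto1/z_i$. This proves (ii) for $(g,n)\neq(0,2)$; for $(0,1)$ we use that $y-\ln x=O(x^{-2})$ for all $s$. The bidifferential $C$ is constant at fixed $x_i$, so $W_{0,2}$ and $\omega_{0,2}$ have the same derivatives. The first has no pole on $z_1=z_2$ and the second has none on $z_1z_2=1$. So (ii) holds for $(0,2)$ as well.

The equation $L_I=0$ is \eqref{lin01} together with \eqref{lingn}. Now form $Q_I$ on the curve $\cc(q,sV,sr)$ itself. Its coefficients in $\hbar$ differ from the left-hand sides of \eqref{QLE} by sums of products $C(x,x_i)\,\varphi(z)$, where $\varphi$ is either another factor $C$ or a left-hand side of \eqref{LLE}. Hence $Q_I/\dd x^2$ is holomorphic at $z=\pm1$. It is also invariant under $\sigma$, so it is a holomorphic function of $(x,s)$ near $(\pm2\sqrt q,0)$. Its Taylor coefficients in $s$ are therefore holomorphic in $x$.
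\end{proof}

\subsection{The cumulants}

Let $\kappa_s$ denote the cumulants of the weight $q^{|\lambda|}\prod_\square(\hbar\ell_\square)^{-2}e^{sS_{V,r}(\lambda)}$. Their coefficients in $q$ and $\hbar$ are entire functions of $s$. Write $\WW_I$ for the tuple $(\WW(x_i))_{i\in I}$, and put $\Omega(x_I)=\kappa_s(\WW_I)$.

\begin{lemma}\label{partside}
The Taylor series of $\Omega$ in $s$ is the expansion at infinity of an admissible family which satisfies \eqref{FLE}. Each of its coefficients in $s$ and $\hbar$ converges for $|q|<\varepsilon$ and $|x_i|\geq R$.
\end{lemma}

\begin{proof}
\textbf{The evolution equation.} If $A$ does not depend on $s$, then $\partial_s\kappa_s(A,\WW_I)=\kappa_s(A,\WW_I,S_{V,r})$. We have
\[
S_{V,r}=\frac1\hbar\oint V(\xi)\,\WW(\xi)-\frac12\oint\!\!\oint r(\xi,\xi')\,\WW(\xi)\,\WW(\xi'),
\]
and the cumulant of a product is
\begin{equation}\label{product}
\kappa(A_I,YY')=\kappa(A_I,Y,Y')+\sum_{J\sqcup J'=I}\kappa(A_J,Y)\,\kappa(A_{J'},Y').
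\end{equation}
Hence the family $a_I=\kappa_s(A,\WW_I)$ satisfies $\partial_sa=\cd a$, where $\cd$ is the linear operator
\begin{multline}\label{flow}
(\cd a)(x_I)=\frac1\hbar\oint V(\xi)\,a(x_I,\xi)-\frac12\oint\!\!\oint r(\xi,\xi')\,a(x_I,\xi,\xi')\\
-\sum_{J\sqcup J'=I}\oint\!\!\oint r(\xi,\xi')\,a(x_J,\xi)\,\Omega(x_{J'},\xi').
\end{multline}
Note that $\cd a$ does not involve $a_\varnothing$. For the moment $\oint$ means termwise extraction of a residue. The resulting sums are finite at each order in $q$ and $\hbar$, because the coefficient of $x^{-k-1}$ in $\WW$ is divisible by $\hbar^k$, while the weight of $\lambda$ has a pole of order $2|\lambda|$ in $\hbar$.

\textbf{Admissibility.} Take $A=\WW(x_1)$ and argue by induction on the order in $s$. At order zero, Proposition~\ref{P1} gives (i), and the series converge for $|x_i|>2\sqrt{|q|}$. Equation \eqref{flow} expresses each coefficient of $s^{j+1}$ in terms of coefficients of $s^0,\dots,s^j$. It preserves the property that only the powers $\hbar^{2g-2+n}$ with $g\in\bz_{\geq0}$ occur, so each power of $\hbar$ receives finitely many terms. By the inductive hypothesis these terms are convergent integrals over $\Gamma$. Every factor in them has at least one variable on $\Gamma$, and $W^\circ$ is holomorphic on $\cs_0\times\Gamma$. The integrals are thus meromorphic on $\cs_0^n$ with poles only along $z_i=\pm1$, and they are holomorphic in $q$ for $|x_i|\geq R$. This proves (ii) and the convergence.

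\textbf{The quadratic equation.} Put $\widehat\WW(x)=\WW(x)-\hbar^{-1}\ln x\,\dd x$, and take $A=\widehat\WW(x)\widehat\WW(x')$. By \eqref{product}, $a_I$ is the bracket in the definition of $Q_I$, without the term $C$. That term is independent of $s$ and occurs only for $I=\varnothing$, so adding it preserves the equation $\partial_sa=\cd a$. Analytic continuation to $z'=1/z$ gives
\[
\partial_sQ=\cd Q .
\]
At $s=0$ we have $Q_I=O(\dd x^2)$ by Lemma~\ref{TRside}. The operator $\cd$ does not act on the variable $z$, so this persists at every order in $s$.

\textbf{The linear equation.} Write $L=a+c$ with $c_I=\delta_{|I|,1}C(x,x_I)$. The family $a$ is obtained by analytic continuation from
\[
A=\widehat\WW(x)+\widehat\WW(x')+\hbar^{-1}(\ln q\,\dd x+s\,\dd V)-s\,\dd\co[\WW],
\]
which depends explicitly on $s$. Therefore
\[
(\partial_sa-\cd a)_I=\hbar^{-1}\delta_{|I|,0}\,\dd V-\dd\co\big[\Omega(\cdot,x_I)\big].
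\]
Since $\oint C(x,\xi)f(\xi)=\dd f(x)$, the right-hand side is exactly $(\cd c)_I$. Thus $\partial_sL=\cd L$. At $s=0$ we have $L=0$ by Lemma~\ref{TRside}, so $L=0$ at every order.
\end{proof}

\subsection{Proof of Theorem~\ref{general}}

At fixed $x_i$, the differential $W_{g,n}$ of $\cc(q,sV,sr)$ is holomorphic for $0<|q|<\varepsilon$ and $|s|<2$. The coefficients of its Laurent expansion in $q$ are holomorphic functions of $s$. By Lemmas~\ref{unique}--\ref{partside}, they have the same Taylor series at $s=0$ as the corresponding coefficients of $\kappa_s(\WW(x_1),\dots,\WW(x_n))$. So the two agree for $|s|<2$. In particular no negative power of $q$ occurs. Setting $s=1$ proves the theorem.\qed

\section{Proof of Theorems~\ref{main} and~\ref{elliptic}}\label{sec:proofs}

\subsection{Curves of any genus}\label{sec:proof1}

First take $m=1$ and $R=1/3$, and define $\cc_h(q,1)=\cc(q,V_{r_1},r_1)$, with $r_1$ as in \eqref{massive2}. We have
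\[
V_{r_1}'(x)=h\ln(1+x^2),\qquad\partial_xr_1(x,\xi)=\frac h{x+\ii-\xi}+\frac h{x-\ii-\xi}.
\]
For $x\in D$ the points $x\pm\ii$ lie outside $\Gamma$. If $\varphi$ is holomorphic on and outside $\Gamma$, including at $\infty$, Cauchy's formula gives $\dd\co[\varphi](x)=h\,[\varphi(x+\ii)+\varphi(x-\ii)]$. Thus \eqref{lin01} and \eqref{lingn} become \eqref{RH1} and \eqref{RH2}. The system \eqref{system} is invariant under $(\Lambda,u,f(x))\mapsto(\Lambda,-u,f(-x))$, so $u=0$ by uniqueness.

For general $m$ we obtain $\cc_h(q,m)$ from $\cc_h(qm^{2h-2},1)$ by replacing $x$ with $mx$ and $y$ with $y+\ln m$. It satisfies \eqref{RH1} and \eqref{RH2}. The rescaling multiplies $\bigotimes_i\ci_{b_i}[\omega_{g,n}]$ by $m^{e(0)}$. By Theorem~\ref{general} and \eqref{massive2},
\[
\ci_{b_1}\otimes\cdots\otimes\ci_{b_n}[\omega_{g,n}]=m^{e(0)}\sum_{d\geq0}c_d\,(qm^{2h-2})^d=\sum_{d\geq0}c_d\,q^dm^{e(d)},\qquad0<|qm^{2h-2}|<\varepsilon .
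\]
Here $c_d$ is the value at $m=1$ of the coefficient of $q^d\hbar^{2g-2+n}$ in
\[
\kappa\Big(\frac{\hbar^{b_1+1}p_{b_1+1}}{(b_1+1)!},\dots,\frac{\hbar^{b_n+1}p_{b_n+1}}{(b_n+1)!}\Big),
\]
computed with the weight \eqref{massive}.

This coefficient is a polynomial in $m$. The weight \eqref{massive} is homogeneous of degree zero if $\hbar$ and $m$ have degree $1$ and $q$ has degree $2-2h$. So the coefficient is homogeneous of degree $e(d)$ in $m$, and equals $c_dm^{e(d)}$. It follows that $c_d=0$ if $e(d)<0$. If $e(d)=0$, then $c_d$ is the value at $m=0$, which is the Gromov--Witten invariant by \eqref{cumGW}. The statement about the limit follows from convergence when $h\geq1$. When $h=0$ nothing depends on $m$. This proves Theorem~\ref{main}.\qed

\subsection{The elliptic case}\label{sec:proof2}

Take $h=m=1$, and let $\Sigma=[-2\gamma,2\gamma]$ be the image of the unit circle. Slit the $x$-sphere along $\Sigma$ and $\Sigma+\ii$. Glue in the annulus $\ca$, attaching the half $|z|>1$ by the map $x(z)$ and the half $|z|<1$ by the map $x(z)+\ii$. The result is a compact Riemann surface $E$ of genus one, on which $\dd x$ is a meromorphic differential.

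\textbf{The coordinate $v$.} The function $v=e^{y(x)-y(x-\ii)}$ is holomorphic and non-zero on the slit sphere, and $v(\infty)=1$. Its continuation through $\Sigma$ is $e^{y(z)-y(x-\ii)}$. By \eqref{RH1}, this equals $q\,v(x+\ii)$ on the half $|z|<1$ of $\ca$. Hence $v$ defines a holomorphic map $E\to\bc^*/q^\bz$. The period of $\dd\ln v$ is $2\pi\ii$ on $\Gamma$, and it is $\pm\ln q$ modulo $2\pi\ii$ on a cycle crossing $\ca$ once. So the map is an isomorphism on first homology, and therefore an isomorphism.

\textbf{The function $x$.} The continuation of $x$ to $\bc^*$ has simple poles at $q^\bz$ and satisfies $x(qv)=x(v)-\ii$. The function in Theorem~\ref{elliptic}, which we now call $\tilde x$, is
\[
\tilde x(v)=\sum_{k\geq0}\frac{q^kv}{1-q^kv}-\sum_{k\geq1}\frac{q^k}{v-q^k},\qquad\tilde x(qv)=\tilde x(v)+1 .
\]
Thus $x+\ii\tilde x$ is an elliptic function with at most one simple pole, and is constant. We have $\oint\tilde x\,\dd\ln v=0$, and $\oint x\,\dd\ln v=\oint x\,\dd y=0$ because $y=\ln x+O(x^{-2})$. Hence $x=-\ii\tilde x$.

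\textbf{The bidifferential.} For $x_2$ in the slit sphere, put $\varphi(z)=W_{0,2}(z,x_2)-W_{0,2}(z,x_2-\ii)$ and
\[
B(x,x_2)=C(x,x_2)+\varphi(x)-\varphi(x-\ii).
\]
Equation \eqref{RH2} gives
\[
C(x,x_2)+\varphi(1/z)-\varphi(x-\ii)=C(x+\ii,x_2)+\varphi(x+\ii)-\varphi(z).
\]
This says that $B(\cdot,x_2)$ extends to a meromorphic differential on $E$. Its only pole is the double pole of $C$ at $x_2$, and its period around $\Sigma$ vanishes. These properties characterise the bidifferential in Theorem~\ref{elliptic}.

\textbf{The periods.} Both zeros of $\dd x$ on $E$ lie in $\ca$. There, $\ln v-y$ is invariant under $\sigma$, and each term of $B-\omega_{0,2}$ is invariant under $\sigma$ in at least one variable. By Lemma~\ref{odd}, the correlators of $(E,x,\ln v,B)$ and of $\cc_1(q,1)$ have the same totally odd part on $\ca^n$. By \eqref{LLE}, the even part of a correlator in any variable is pulled back from a holomorphic form on $D$. Its integral against a power of $x$ over a loop around $\Sigma$ therefore vanishes. Hence the two spectral curves have the same periods.

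For small $q$, a loop around $\Sigma$ can be moved to the circle $|v|=1/2$ without crossing a pole, since $v$ is close to $x/(x-\ii)$ on $\Gamma$. Under the hypothesis of Theorem~\ref{elliptic} we have $e(d)=0$ for all $d$. So replacing $x$ by $\tilde x=\ii x$ does not change the periods, and Theorem~\ref{main} identifies them with the Gromov--Witten series. This proves Theorem~\ref{elliptic}.\qed

\section{Non-stationary invariants and local curves}\label{sec:more}

\subsection{Descendants of the unit class}

Let $\chi=2-2h$, and let $t^0_l$, for $l\geq1$, be the variable attached to $\tau_l(1)$. Let $\phi$ be the compositional inverse of $\psi(x)=x-\sum_{l\geq1}t^0_l\,x^l/l!$, and put
\[
\Phi(x,x')=\ln\frac{\phi(x)-\phi(x')}{x-x'}.
\]
If only finitely many $t^0_l$ are non-zero and they are small, then $\phi$ and $\Phi$ are holomorphic near the origin.

\begin{theorem}\label{nonstat}
Let $r=r_m-\chi\Phi$, and let $W_{g,n}$ be the differentials \eqref{Wdef} of $\cc(m^{2h}q,V_r,r)$. The coefficient of $q^d$ in
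\[
\oint\!\cdots\!\oint\ \prod_{i=1}^n\frac{\phi(x_i)^{b_i+1}}{(b_i+1)!}\ W_{g,n}
\]
is polynomial in $m^2$ and holomorphic in the $t^0_l$. At $m=0$ its Taylor series is
\[
\Big\langle e^{\sum_{l\geq1}t^0_l\tau_l(1)}\prod_{i=1}^n\tau_{b_i}(\omega)\Big\rangle_g^d .
\]
\end{theorem}

The string and divisor equations then give all invariants of positive degree with even insertions. Odd classes are reduced to even ones in \cite{OPVir}.

\begin{proof}
Let $Z$ be the left-hand side of \eqref{GWH} with the insertions $\sum_{l\geq1}t^0_l\tau_l(1)$ included. Put $\tilde t_l=t^0_l-\delta_{l,1}$ and $H_k=\sum_{j=1}^k1/j$. The Virasoro constraints of \cite{OPVir}, restricted to these variables, state that $(L'_k+\chi L''_k)Z=0$ for $k\geq0$, where
\begin{align*}
L'_k&=\sum_{l\geq1}\frac{(k+l)!}{(l-1)!}\,\tilde t_l\frac{\partial}{\partial t^0_{k+l}}+\sum_{l\geq0}\frac{(k+l+1)!}{l!}\,t^1_l\frac\partial{\partial t^1_{k+l}},\\
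L''_k&=\sum_{l\geq1}\frac{(k+l)!}{(l-1)!}(H_{k+l}-H_{l-1})\,\tilde t_l\frac\partial{\partial t^1_{k+l-1}}+\frac{\hbar^2}2\sum_{j=0}^{k-2}(j+1)!\,(k-j-1)!\frac{\partial^2}{\partial t^1_j\,\partial t^1_{k-j-2}}.
\end{align*}
The only term which lowers the degree in $t^0$ is $-(k+1)!\,\partial/\partial t^0_{k+1}$, so the constraints determine $Z$ from its value at $t^0=0$. We claim that
\begin{equation}\label{Zfull}
Z=\sum_\lambda q^{|\lambda|}\prod_\square(\hbar\ell_\square)^{2h-2}\ \exp\Big(\frac1\hbar\pp_\lambda[T\circ\phi]-\chi S_\Phi(\lambda)\Big).
\end{equation}
At $t^0=0$ this is \eqref{GWH}. It remains to check that each summand satisfies the constraints.

The derivation $L'_k$ sends $\psi$ to $x^{k+1}\psi'$ and $T$ to $x^{k+1}T'$. Hence it sends $\phi$ to $-\phi^{k+1}$, it annihilates $T\circ\phi$, and it sends $\Phi$ to $-G$, where
\[
G(x,x')=\sum_{j=0}^k\phi(x)^{k-j}\phi(x')^j .
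\]
So $L'_k$ multiplies the summand by $\chi S_G(\lambda)$. The substitution $x'=\psi(\zeta)$ gives
\[
V_G(x)=\sum_{j=0}^k\phi(x)^{k-j}\int_0^{\phi(x)}\zeta^j\psi'(\zeta)\,\dd\zeta=-\sum_{l\geq1}\frac{H_{k+l}-H_{l-1}}{(l-1)!}\,\tilde t_l\,\phi(x)^{k+l}.
\]
The derivative $\partial/\partial t^1_b$ multiplies the summand by $\hbar^{-1}\pp_\lambda[\phi^{b+1}]/(b+1)!$. Since $\pp_\lambda[1]=0$, the operator $L''_k$ multiplies it by
\[
-\frac1\hbar\pp_\lambda[V_G]+\frac12\pp_\lambda^{\otimes2}[G]=-S_G(\lambda).
\]
This proves \eqref{Zfull}.

By Lemma~\ref{hooks}, the weight in Theorem~\ref{general} for $\cc(m^{2h}q,V_r,r)$ is proportional to the product of \eqref{massive} and $e^{-\chi S_\Phi(\lambda)}$. This product is polynomial in $m^2$, and its coefficients in $\hbar$ are holomorphic in the $t^0_l$. At $m=0$ it is the summand of \eqref{Zfull} at $T=0$. The theorem follows by differentiating $\ln Z$ with respect to $t^1_{b_1},\dots,t^1_{b_n}$.
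\end{proof}

\subsection{Local curves}

Let $L_1$ and $L_2$ be line bundles on $X$ of degrees $h-1+k$ and $h-1-k$, with $L_1\otimes L_2\cong K_X$. For $d\geq1$ let $N_{g,d}$ be the connected Gromov--Witten invariant of the total space of $L_1\oplus L_2$, defined by localisation with respect to the antidiagonal torus. Bryan and Pandharipande \cite[Section~7]{BP} proved that
\begin{equation}\label{BPformula}
\exp\sum_{g\geq0,\,d\geq1}N_{g,d}\,\hbar^{2g-2}q^d=\sum_\lambda\big((-1)^kq\big)^{|\lambda|}\,e^{\ii k\hbar p_2(\lambda)/2}\prod_\square\Big(2\sin\frac{\hbar\ell_\square}2\Big)^{2h-2}.
\end{equation}

\begin{theorem}\label{local}
Put $r(x,x')=\varrho(x-x')$ and $V=V_r+\ii kx^2/2$, where
\[
\varrho(x)=h\ln\Big(1+\frac{4\sin^2(x/2)}{m^2}\Big)-\ln\frac{4\sin^2(x/2)}{x^2}.
\]
Let $W_{g,1}$ be the differentials \eqref{Wdef} of $\cc\big((-1)^km^{2h}q,V,r\big)$. For $g\geq0$ and $d\geq1$, the coefficient of $q^d$ in $\ci_0[W_{g,1}]$ is a polynomial in $m^2$ with constant term $d\,N_{g,d}$.
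\end{theorem}

\begin{proof}
By Lemma~\ref{hooks}, the weight in Theorem~\ref{general} is proportional to
\[
w(\lambda)=\big((-1)^kq\big)^{|\lambda|}\,e^{\ii k\hbar p_2(\lambda)/2}\prod_\square\frac{\big(m^2+4\sin^2(\hbar\ell_\square/2)\big)^h}{4\sin^2(\hbar\ell_\square/2)}.
\]
This is polynomial in $m^2$, and at $m=0$ it is the summand of \eqref{BPformula}. Since $p_1=|\lambda|-\frac1{24}$, Theorem~\ref{general} with $n=1$ gives
\[
\sum_{g\geq0}\hbar^{2g-2}\,\ci_0[W_{g,1}]=-\frac1{24}+q\frac{\partial}{\partial q}\ln\sum_\lambda w(\lambda).\qedhere
\]
\end{proof}

\appendix

\section{The first terms}

The following computation is not needed for the proofs. It tests the signs and normalisations in Theorem~\ref{main}. Take $m=1$. The partitions of size at most two give
\[
\ln\sum_\lambda w(\lambda)=q\,\frac{(1+\hbar^2)^h}{\hbar^2}+q^2\,\frac{(1+\hbar^2)^h\big[(1+4\hbar^2)^h-(1+\hbar^2)^h\big]}{2\hbar^4}+O(q^3).
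\]
For $h\geq1$ the top power of $\hbar$ in degree two is $\frac12(4^h-1)\hbar^{4h-4}$, which counts the connected unramified double covers of $X$. The lowest powers of $\hbar$ predict
\begin{equation}\label{predict}
\ci_0^{\otimes3}[\omega_{0,3}]=q+12hq^2+O(q^3),\qquad\ci_0[\omega_{1,1}]=-\tfrac1{24}+hq+O(q^2).
\end{equation}

On the other side, \eqref{system} and \eqref{dyson} give $\gamma^2=q+4hq^2+O(q^3)$ and, modulo $q^2$ at fixed $z$,
\[
y=\ln(\gamma z)+\frac{hq}{z^2},\qquad\omega_{0,2}=\Big(\frac1{(z_1-z_2)^2}+\frac{2hq}{z_1^2z_2^2}\Big)\dd z_1\dd z_2,\qquad\frac\nu\gamma=\Big(1+\frac{2hq}{z^2}\Big)\dd z,
\]
where $\nu(z)=\ci_0[\omega_{0,2}(\cdot,z)]$. The recursion \eqref{TR} gives
\[
\ci_0^{\otimes3}[\omega_{0,3}]=\sum_{a=\pm1}\Res_{z=a}\frac{\nu^3}{\dd x\,\dd y}=\gamma^2\big(1+8hq+O(q^2)\big).
\]
With $z=\pm e^t$, it also gives, modulo $q^2$,
\[
\ci_0[\omega_{1,1}]=\Res_{t=0}\ \frac{1+2hq}{2t-2hq\sinh2t}\Big(\frac1{4\sinh^2t}+2hq\Big)\dd t=-\frac1{24}+hq .
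\]
Both agree with \eqref{predict}.

\end{document}
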